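# The functional equation of the standard $L$-function for all cusp forms on $G_2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the functional equation of the completed standard $L$-function for every cuspidal automorphic representation of split $G_2$ over every number field, twisted by any Hecke character. There is no hypothesis on the level, the archimedean type, the Fourier coefficients or the theta lifts.

## 1. Results

Let $k$ be a number field, $G$ the split group $G_2$, $\pi$ a cuspidal automorphic representation of $G(\mathbb A_k)$, and $\chi$ a Hecke character. The local $L$-, $\varepsilon$- and $\gamma$-factors of $\pi_v\times\chi_v$ are those of $(\mathrm{Std}\circ\varphi_{\pi_v})\otimes\chi_v$. The parameter $\varphi_{\pi_v}$ is that of Langlands at the archimedean and unramified places, and that of Gan–Savin [GS1] elsewhere. Let $\Lambda$ be the product of all the local $L$-factors.

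**Theorem 1.** *For all $k$, $\pi$ and $\chi$,*
$$\Lambda(s,\pi\times\chi)=\varepsilon(s,\pi\times\chi)\,\Lambda(1-s,\pi\times\chi^{-1}).$$

**Corollary 2.** *Let $\pi$ be generated by any level one cuspidal quaternionic eigenform on $G_2/\mathbb Q$ of weight $\ell\ge2$, even or odd. Then*
$$\Gamma_{\mathbb C}(s+\ell-1)\Gamma_{\mathbb C}(s+\ell)\Gamma_{\mathbb C}(s+2\ell-1)\Gamma_{\mathbb R}(s+1)\,L(\pi,\mathrm{Std},s)$$
*is invariant under $s\mapsto1-s$.*

Indeed, this function is $\Lambda(s,\pi)$, and $\varepsilon=i^{(2\ell-1)+(2\ell+1)+(4\ell-1)+1}=1$.

**Previous results.**

- Gurevich–Segal [GuS] and Segal [S] proved meromorphic continuation of the partial $L$-function for all $\pi$.
- Çiçek, Davidoff, Dijols, Hammonds, Pollack and Roy [C+] proved Corollary 2 for even $\ell$, assuming that the Fourier coefficient at $\mathbb Z^3$ is nonzero. This excludes, for example, the eigenforms of weights 9 and 11 in [P].
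- Globally generic $\pi$ can be studied through their theta lifts to $\mathrm{PGSp}_6$ [GRS].
- Gan–Savin [GS2] proved the functional equation, also for $\mathrm{GL}_r$-twists, when $k$ is totally real, $\pi_\infty$ is spherical, and a suitable global theta lift is nonzero. They also treat forms of $G_2$ that are compact at infinity. They leave the case of general $\pi$ open. Theorem 1 settles it for split $G_2$ and $r=1$.
- Recent trace formula work treats the endoscopic spectrum [T] and proposes a weak classification [Tr]. A weak transfer does not by itself identify the archimedean and ramified factors.

Sections 2–6 prove Theorem 1 when $\pi$ is unramified at all finite places, and hence Corollary 2. They use neither theta lifts nor the trace formula. The ramified case (Section 7) uses [GS1, GS2], which rest on Arthur's transfer for $\mathrm{Sp}_6$.

**Method.** The Gurevich–Segal integral unfolds to a non-unique model, so its local gamma factor is a priori an operator. We find the eigenvalues of this operator from asymptotics along the centre of the Heisenberg Levi subgroup. There the integral degenerates to a Tate integral and a Godement–Jacquet integral. The asymptotic method goes back to Harish-Chandra and Casselman. The normalization of the intertwining operator follows Shahidi and Lapid–Rallis. The use of Poincaré series follows Henniart, Shahidi and Prasad–Schulze-Pillot.

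**Conventions.** Take $\psi=\psi_{\mathbb Q}\circ\mathrm{tr}_{k/\mathbb Q}$, with $\psi_{\mathbb Q,\infty}(x)=e^{2\pi ix}$. Then $\psi_v$ depends only on $k_v$. On matrices, $\hat\phi(m)=\int\phi(y)\psi(\mathrm{tr}\,my)\,dy$ with self-dual measure, and $d^\times t=dt/|t|$.

Characters need not be unitary. We absorb $s$ into $\chi$: factors written without $s$ are evaluated at $1/2$. A statement holds for *general* $\chi$ if, in each family $\chi_0|\cdot|^s$, it holds outside a countable set of $s$. For a large finite set of places $S$, put
$$\rho(\pi,\chi)=\frac{L^S(\pi\times\chi^{-1})}{L^S(\pi\times\chi)}\prod_{v\in S}\gamma(\pi_v\times\chi_v).$$
It suffices to prove that $\rho=1$ for general $\chi$.

## 2. The Rankin–Selberg integral

Work first over a field $F$ of characteristic zero. Let $\mathfrak h$ be split of type $D_4$, so that $\mathfrak g=\mathfrak h^{S_3}$. Let $e_\theta$ be a highest root vector, $a_t=\theta^\vee(t)$ and $A=\{a_t\}$. The torus $A$ defines a grading $\mathfrak h=\bigoplus_{|j|\le2}\mathfrak h_j$ and opposite Heisenberg parabolics $P=MN$ and $\bar P=M\bar N$ of $G$.

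Identify $M$ with $\mathrm{GL}(V)=\mathrm{GL}_2$ so that
$$a_t=t,\qquad \mathfrak h_2=\det,\qquad \mathfrak h_1=V^{\otimes3}\otimes{\det}^{-1},\qquad \delta_P=|\det|^3 .$$
Then $\mathfrak g_1$ consists of the symmetric tensors, that is, binary cubics. Let $Q=M_QU_Q$ be the other standard maximal parabolic, and $U$ the standard maximal unipotent subgroup.

Let $\omega\in\mathfrak g_1(F)$ be *nondegenerate*, meaning that it has distinct roots, and let $E$ be its cubic étale algebra. The six pure tensors over $\bar F$ with symmetrization $\omega$ form an $S_3$-torsor. Twisting by it gives the quasi-split group $H=\mathrm{Spin}_8^E\supset G$ and a rational pure tensor $e\in\mathfrak h_1$. From now on $\mathfrak h=\mathrm{Lie}\,H$.

Define $\omega:N\to F$ by $ne=e+\omega(n)e_\theta$. Put $\psi_\omega=\psi\circ\omega$ and $N^0=\ker\omega$, and let $n_x\in N$ satisfy $\omega(n_x)=x$.

Let $\mathcal C$ be the minimal nilpotent orbit in $\mathfrak h$, and $X$ its projectivization. For $m\in M$, the map $\det(m)^{-1}\mathrm{Ad}(m)$ preserves $\mathcal C$ and fixes $e_\theta$. So applying it to $\omega$ conjugates all our constructions by $m$.

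Over local fields or adeles, let $I(\chi)$ be the space of smooth functions on $\mathcal C$ with
$$f(tx)=\chi(t)^{-1}|t|^{-5/2}f(x).$$
This is the Heisenberg degenerate principal series of $H$. Globally, put
$$\mathcal E(f)(g)=\sum_{x\in X(k)}f(g^{-1}x),\qquad \mathcal L_\omega(\xi)=\int_{N(k)\backslash N(\mathbb A)}\xi(n)\psi_\omega(n)^{-1}dn\quad(\xi\in\pi).$$
Langlands' continuation and functional equation for $\mathcal E$ hold for smooth $f$, continuously in $f$ [L]. We use three further known results.

**(A)** [GuS, S] The $G$-orbits on $X$ are the following:

- the open orbit of $[e]$, with stabilizer $AN^0$;
- the orbit of $[e_\theta]$, with stabilizer $P$;
- at most three orbits of root lines in $\mathfrak h_1$, each with stabilizer $M_Q[U_Q,U_Q]$.

**(B)** [G, Theorem 3.1] Every cuspidal $\pi$ has $\mathcal L_\omega\neq0$ for some nondegenerate $\omega\in\mathfrak g_1(k)$.

**(C)** [S] Let $S$ be large. Extend $f\in I(\chi_S)$ and $\xi\in\pi_S$ by the spherical vectors $f_v^0,\xi_v^0$ outside $S$. For $\mathrm{Re}\,\chi\gg0$,
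$$\int_{G(k)\backslash G(\mathbb A)}\mathcal E(f)\,\xi=\frac{L^S(\pi\times\chi)}{d^S(\chi)}\int_{N^0(k_S)\backslash G(k_S)}f(g^{-1}e)\,\mathcal L_\omega(g\xi)\,dg,$$
where $d(\chi)=L(\tfrac52,\chi)\,L(1,\chi^2)\,L(\tfrac32,\chi\circ N_{E/k})/L(\tfrac32,\chi)$.

## 3. Local preparations

In Sections 3 and 4, $F$ is either a $p$-adic field or $k_\infty=k\otimes\mathbb R$. In the second case $\omega$ is $k$-rational, representations are Casselman–Wallach, and functionals are continuous. We write $\mathcal S$ for Schwartz spaces. Let $\pi$ be an irreducible representation of $G=G(F)$.

### 3.1. The functional attached to a pairing

Let $Z:I(\chi)\times\pi\to\mathbb C$ be $G$-invariant. By Frobenius reciprocity, for Schwartz sections $f$ on the open orbit,
$$Z(f,\xi)=\int_{AN^0\backslash G}f(g^{-1}e)\,\mathcal T(g\xi)\,dg, \tag{1}$$
where $\mathcal T$ is $N^0$-invariant and $\mathcal T(a_t\xi)=\chi(t)^{-1}|t|^{5/2}\mathcal T(\xi)$.

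For $\phi\in\mathcal S(F)$ put $\mathcal T(\phi,\xi)=\int\phi(x)\mathcal T(n_{-x}\xi)\,dx$. By $AN$-equivariance there is a unique $(N,\psi_\omega)$-functional $\mathcal L=\operatorname{res}Z$ such that
$$\mathcal T(\hat h,\xi)=\int h(t)\chi(t)|t|^{-5/2}\mathcal L(a_t\xi)\,d^\times t\qquad(h\in C_c^\infty(F^\times)). \tag{2}$$

Let $\mathcal D=C_c^\infty(N,\psi_\omega^{-1}\backslash G)$. For $\Phi\in\mathcal D$ define
$$(\iota_\chi\Phi)(g^{-1}e)=\int\Phi(a_tg)\chi(t)^{-1}|t|^{-5/2}d^\times t.$$
Its value at $n_{-x}g$ is $\hat h_g(x)$, where $h_g(t)=\Phi(a_tg)\chi(t)^{-1}|t|^{-7/2}$. So it is a Schwartz section on the open orbit, and extension by zero gives a $G$-embedding $\iota_\chi:\mathcal D\to I(\chi)$. By (1) and (2),
$$Z(\iota_\chi\Phi,\xi)=\int_{N\backslash G}\Phi(g)\mathcal L(g\xi)\,dg. \tag{3}$$
By Fourier inversion, the last integral in (C) also equals $\int_{N\backslash G}\Phi(g)\mathcal L_\omega(g\xi)\,dg$ when $f=\iota_\chi\Phi$.

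### 3.2. The intertwining operator

Let $\bar N_H=\exp(\mathfrak h_{-1}+\mathfrak h_{-2})$. The map $\bar n\mapsto\bar ne_\theta$ identifies $\bar N_H$ with the big cell of $X$, and embeds $\mathcal S(\bar N_H)$ in $I(\chi)$. We call the complement of the big cell the *boundary*.

The subgroup $\bar N$ is normal in $\bar N_H$, with quotient $V^*\oplus V^*$. The point $e+e_\theta$ lies in the big cell. Its image in $V^*\oplus V^*$ is a basis, because the three factors of $e$ are pairwise non-proportional. Identify $\bar N_H/\bar N$ with $\mathrm{Mat}_2(F)$ so that this image is $1$ and $\mathrm{Ad}(m)y=ym^{-1}$. Then $\bar P$ acts simply transitively on the part of the big cell where $\det y\ne0$.

For $f\in\mathcal S(\bar N_H)$ let $f^\flat\in\mathcal S(\mathrm{Mat}_2)$ be its integral along $\bar N$. Put $J_m(f)=\widehat{f^\flat}(m)$ for $m\in\mathrm{GL}_2$. Changes of variable give
$$(mf)^\flat(y)=\chi(\det m)|\det m|^{-1/2}f^\flat(ym),\qquad J_m(f)=\chi(\det m)|\det m|^{-5/2}J_1(m^{-1}f). \tag{4}$$

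Let $q\in\mathrm{Sym}^4\mathfrak h_{-1}$ be Cayley's hyperdeterminant, a polynomial on $\mathfrak h_1$. The dual of $\mathrm{Mat}_2$ is the kernel of symmetrization in $\mathfrak h_1$. On it, $q$ is an $\mathrm{SL}_2$-invariant quartic, hence a multiple of $\det^2$. The multiple is nonzero, as the tensor $e_{100}-e_{010}+e_{101}-e_{110}$ shows. We also have:

$(\star)$ *If $x$ is a boundary point and $\mathfrak s_x\subset\mathfrak h_{-1}$ is the image of its stabilizer in $\bar{\mathfrak n}_H$, then $q\in\mathfrak s_x\,\mathrm{Sym}(\mathfrak h_{-1})$.*

To see this, use the Bruhat decomposition over $\bar F$ to assume $x=[e_\alpha]$ for a root $\alpha\ne\theta$. Each monomial $e_{\delta_1}\cdots e_{\delta_4}$ of $q$ has weight $-2\theta$, so $\sum\langle\delta_i,\alpha^\vee\rangle\ge-2$. Hence some $\langle\delta_i,\alpha^\vee\rangle\ge0$, and then $[e_{\delta_i},e_\alpha]=0$.

In particular, for invertible $m$, the character $\psi(\mathrm{tr}\,my)$ of $\bar N_H$ is nontrivial on the stabilizer of every boundary point.

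When $F=k_\infty$, replace $q$ by the product of its copies over all embeddings $k\to\mathbb C$, and lift it to $\mathcal U=U(\bar{\mathfrak n}_H)$. Then $J_m\circ q=\mathsf q(m)J_m$, where $\mathsf q$ has no zeros on $\mathrm{GL}_2(F)$.

The convolution algebra $\mathcal S(\bar N_H/\bar N)$ acts on the $\bar N$-invariant functionals $T$ on $I(\chi)$. For $\beta\in C_c^\infty(\mathrm{GL}_2)$, write $T\mapsto T_\beta$ for the convolution that multiplies each $J_m$ by $\beta(m)$.

**Lemma 3.** *(a) If $T$ is $\bar N$-invariant and vanishes on $\mathcal S(\bar N_H)$, then $T_\beta=0$.*

*(b) Let $F=k_\infty$. Suppose $T$ is killed by a power of $\bar{\mathfrak n}$, and its restriction to $\mathcal S(\bar N_H)$ is $\bar N$-invariant. Then $T\circ q^j$ is $\bar N$-invariant for large $j$.*

*Proof.* In the $p$-adic case, $(\star)$ and Bruhat theory show that $(I(\chi)/\mathcal S(\bar N_H))_{\bar N}$ has zero twisted coinvariants at every invertible $m$. This gives (a).

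Let $F=k_\infty$, and let $\mathfrak a\subset\mathcal U$ be the two-sided ideal generated by $q$ and the centre $\mathfrak h_{-2}$. Let $\mathcal K$ be a finitely generated $\mathcal U$-module of functionals, supported on the boundary and killed by a power of $\mathfrak h_{-2}$. We claim that a power of $\mathfrak a$ kills $\mathcal K$.

Filtering by the kernels of powers of $\mathfrak h_{-2}$, we may assume that $\mathfrak h_{-2}$ kills $\mathcal K$. Next filter by support, using the finitely many orbits of the parabolic normalizing $\bar N_H$. Then filter by transversal order and by a composition series of the normal jets. These filtrations are finite because $\mathcal U$ is noetherian.

We are reduced to $\mathfrak h_{-2}$-invariant distributions on one orbit, for an equivariant bundle on whose fibres the stabilizers in $\bar N_H$ act trivially. Such a distribution factors through integration along the orbits of $\exp\mathfrak h_{-2}$. On the resulting invariant sections, $\mathcal U$ acts through $\mathrm{Sym}(\mathfrak h_{-1})$. The derivative of such a section along $\mathfrak s_x$ vanishes at $x$. So $q$ acts as zero by $(\star)$, and the claim follows.

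In (a) we get $T\circ q^j=0$, so $T_\beta=(T\circ q^j)_{\beta/\mathsf q^j}=0$. For (b), apply the claim to $\mathcal K=T\circ\bar{\mathfrak n}\,\mathcal U$, and note that $q^jY\in Y\mathfrak a^j+\mathfrak h_{-2}\mathfrak a^{j-1}$ for $Y\in\bar{\mathfrak n}$. ∎

The integral defining $J_1$ converges on all of $I(\chi)$ for $\mathrm{Re}\,\chi\gg0$. In the $p$-adic case it is entire in $\chi$, by $(\star)$ and the usual stabilization of Jacquet integrals. Globally, $(\star)$ shows that the corresponding Fourier coefficient of $\mathcal E(f)$ along $\bar N_H$ is $\prod_vJ_1(f_v)$. This gives meromorphic continuation over $k_\infty$ as well.

By Lemma 3(a), every functional with the same $\bar N_H$-equivariance as $J_1$ is a multiple of $J_1$. For general $\chi$ we may therefore rescale the standard intertwining operator to $\mathcal M_\chi:I(\chi)\to I(\chi^{-1})$ with $J_1\circ\mathcal M_\chi=J_1$. By (4),
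$$J_m\circ\mathcal M_\chi=\chi(\det m)^{-2}J_m. \tag{5}$$

### 3.3. Two facts about gamma factors

**Lemma 4** (Tate, Godement–Jacquet). *Let $n\le2$, and let $\sigma$ be the twist of a fixed irreducible representation of $\mathrm{GL}_n(F)$ by a general $\chi$. Suppose that $D:\mathcal S(\mathrm{Mat}_n)\times\sigma\to\mathbb C$ satisfies*
$$D(\phi(\cdot\,m),\sigma(m)\xi)=|\det m|^{-n/2}D(\phi,\xi).$$
*Then there is a functional $l$ on $\sigma$ such that*
$$D(\phi,\xi)=\int\phi(y)\,l(\sigma(y)\xi)\,|\det y|^{n/2}d^\times y\quad\text{if }\phi\in C_c^\infty(\mathrm{GL}_n),$$
$$D(\phi,\xi)=\gamma(\sigma)^{-1}\int\hat\phi(m)\,l(\sigma(m)^{-1}\xi)\,|\det m|^{n/2}d^\times m\quad\text{if }\hat\phi\in C_c^\infty(\mathrm{GL}_n).$$
*If $l=0$, then $D=0$.*

*Proof.* Frobenius reciprocity gives the two formulas with possibly different functionals $l,l'$.

No nonzero $D$ is supported on $\det=0$. In the $p$-adic case, the stabilizer of a singular matrix contains a mirabolic subgroup, so such a $D$ would force $\chi$ to match one of finitely many exponents. In the archimedean case, Capelli's identity says that $\det(y)\det(\partial_y)$ acts on $D$ by a scalar that is a nonconstant polynomial in $s$. So for general $\chi$, no product of powers of $\det y$ and its conjugates kills $D$.

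Left translation acts in the same way on $l$ and $l'$. After left convolution by an approximate identity we may therefore assume $l\in\sigma^\vee$. By the previous paragraph, $D$ is then the Godement–Jacquet integral at $1/2$. Its functional equation [GJ] gives $l=l'$. ∎

Let $\pi_N$ be the Jacquet module, taken Hausdorff in the archimedean case. It has finite length. Put
$$\gamma^\circ(\pi,\chi)=\chi(-1)\,\gamma(\pi\times\chi)/\gamma(\chi).$$

**Lemma 5.** *If $F$ is $p$-adic, assume $\pi$ is unramified. Let $\tau\otimes|\det|^{3/2}$ be an irreducible subquotient of $\pi_N$, and let $\nu$ be the central character of $\tau$. Put $g_\tau(\chi)=\gamma(\tau\otimes\chi)\gamma(\nu\chi)$. Then*
$$\gamma^\circ(\pi,\chi)=g_\tau(\chi)/g_\tau(\chi^{-1}).$$

*Proof.* We have $\mathrm{Std}\circ\varphi_\tau=\varphi_\tau\oplus\varphi_\tau^\vee\oplus\nu\oplus\nu^{-1}\oplus1$, and $\gamma(\varphi)\gamma(\varphi^\vee)=(\det\varphi)(-1)$. So it suffices to show that $\mathrm{Std}\circ\varphi_\pi$ and $\mathrm{Std}\circ\varphi_\tau$ have the same twisted $\gamma$-factors. This is clear in the unramified case. Archimedean multiplicativity is left as a question in [GS2], so we prove it, one place at a time.

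For a parameter $\varphi$ of $W_{\mathbb R}=\mathbb C^\times\sqcup j\mathbb C^\times$, write $\varphi(z)=z^\lambda\bar z^{\lambda'}$ and put $\kappa=e^{\pi i\lambda}\varphi(j)$. Let $\Gamma^*(z)=(2\pi i)^{-z}\Gamma(z)$. If $\varphi$ takes values in $\mathrm{GL}_n(\mathbb C)$, then
$$\gamma(s,\varphi,\psi)^{-1}=\det\Gamma^*(s+\lambda)\cdot\det(1+e^{\pi is}\kappa). \tag{6}$$
For characters this is Tate's formula. For an irreducible two-dimensional $\varphi$, let $a,b$ be the eigenvalues of $s+\lambda$, with $a-b>0$. The right side of (6) is $\Gamma^*(a)\Gamma^*(b)(1-e^{2\pi ib})$. By the reflection formula this equals $i^{b-a-1}\Gamma_{\mathbb C}(a)/\Gamma_{\mathbb C}(1-b)$, as required.

The same computation, applied to induced characters, shows that complex $\gamma$-factors depend only on the infinitesimal character. The infinitesimal characters of $\pi$ and $\tau$ agree. It remains to show, over $\mathbb R$, that $\kappa(\pi)$ and $\kappa(\tau)$ are conjugate in the dual group.

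The semisimple element $\kappa$ is the first component of the geometric parameter of [ABV]. By [ABV, Proposition 1.11], the orbit attached to a standard module lies in the closure of the orbit attached to each of its constituents. Semisimple classes are closed. Hence every constituent of a principal series $\mathrm{Ind}(\eta)$ has $\kappa$ conjugate to $\kappa(\eta)$.

Embed $\pi$ in $\mathrm{Ind}^G(\eta_0)$ and $\tau$ in $\mathrm{Ind}^M(\eta)$. Casselman's Jacquet functor is exact, so $\eta$ is a normalized exponent of $\mathrm{Ind}^G(\eta_0)$. Every such exponent is a Weyl conjugate of $\eta_0$ times an algebraic character [HS]. Algebraic characters have $\kappa=1$. Thus $\kappa(\tau)\sim\kappa(\eta)\sim\kappa(\eta_0)\sim\kappa(\pi)$. ∎

## 4. The local functional equation on leading terms

Let $B(f,\xi)$ be an $N$-invariant pairing between a smooth $N$-module and $\pi$. The three examples we need are $\mathcal L$, $\mathcal T(\phi,\xi)$ and $Z$.

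If $F$ is $p$-adic, there is a unique pairing $B_*$, factoring through $\pi_N$, such that $B(f,a_t\xi)=B_*(f,a_t\xi)$ for $|t|$ small in terms of $f$ and $\xi$. Indeed, $B(f,a_t(n\xi-\xi))=0$ for small $t$, and $A$ acts locally finitely on $\pi_N$.

If $F=k_\infty$, let $u\in\mathbb R_{>0}\subset F^\times$, and let $h_0$ be the infinitesimal generator of $a_u$. The Harish-Chandra homomorphism gives a monic polynomial $p$, of some degree $d$, and an identity $p(h_0)=\sum X_i\Delta_i$ on $\pi$. Here $X_i\in\mathfrak g_{j_i}$ with $j_i\in\{1,2\}$, and $\Delta_i\in U(\mathfrak g)$ has degree less than $d$. Hence
$$p(u\partial_u)\,B(f,a_u\xi)=-\sum u^{j_i}B(X_if,a_u\Delta_i\xi). \tag{7}$$
Starting from moderate growth and iterating (7), as in [W, §15.2], we obtain an expansion
$$B(f,a_u\xi)\sim\sum_rB_r(f,a_u\xi)\qquad(u\to0).$$
The index $r$ runs over a discrete set of reals, bounded below. The $r$-th term is a finite sum of terms $u^\mu(\log u)^j$ with $\mathrm{Re}\,\mu=r$. The pairings $B_r$ and the remainder estimates are continuous in $(f,\xi)$. Comparing expansions gives, for $X\in\mathfrak g_j$ and $Y\in\mathfrak g_{-j}$ with $j>0$,
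$$B_r(f,X\xi)=-B_{r-j}(Xf,\xi),\qquad Z_r(Yf,\xi)=-Z_{r-j}(f,Y\xi). \tag{8}$$

**Lemma 6.** *Let $\mathcal L\ne0$ be an $(N,\psi_\omega)$-functional. If $F=k_\infty$, then some $\mathcal L_r\neq0$. If $F$ is $p$-adic and $\pi$ is unramified, then $\mathcal L_*\ne0$.*

*Proof.* Let $F=k_\infty$. The estimate below is in the spirit of Goodman–Wallach. Equation (7) reads $p(u\partial_u)\mathcal L(a_u\xi)=u\,\mathcal L(a_u\Delta\xi)$, with $\deg\Delta<d$.

Suppose that all $\mathcal L_r$ vanish, and take $b$ larger than the real parts of the roots of $p$. Then $|\mathcal L(a_u\xi)|\le u^b\|\xi\|$ for $u\le1$, for some continuous seminorm. Integrating the differential equation from $0$, $n$ times over, gives
$$|\mathcal L(\xi)|\le\|\Delta^n\xi\|/(n!)^d .$$
A $K$-finite vector $\xi$ is analytic, so $\|\Delta^n\xi\|\le C^{n+1}(n!)^{d-1}$. Thus $\mathcal L$ kills all $K$-finite vectors, a contradiction.

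Let $F$ be $p$-adic, with integers $\mathcal O$ and uniformizer $\varpi$. By the Iwasawa decomposition, $\mathcal L(m\xi^0)\ne0$ for some $m\in M$. Then $\psi_\omega$ is trivial on $mN(\mathcal O)m^{-1}$. The Hecke operator $\mathsf T\xi=\int_{N(\mathcal O)}na_\varpi\xi\,dn$ is invertible on the finite-dimensional space of Iwahori-fixed vectors. On that space $\mathcal L(m\mathsf T^j\xi)=\mathcal L(a_\varpi^jm\xi)$. If $\mathcal L_*=0$, this vanishes identically for large $j$. Taking $\xi=\mathsf T^{-j}\xi^0$ gives a contradiction. ∎

Fix a composition series $0=W_0\subset\dots\subset W_n=\pi_N$. For $F=k_\infty$ write $n=n(\pi)$, and define $\operatorname{ord}\mathcal L=(r,i)$ as follows. The number $r$ is least with $\mathcal L_r\ne0$. By (8), $\mathcal L_r$ then factors through $\pi_N$, and $i$ is least with $\mathcal L_r(W_i)\ne0$.

Order these pairs lexicographically, and put $\operatorname{ord}0=\infty$. The central character of $W_i/W_{i-1}$ determines $r$. So $\operatorname{ord}$ takes at most $n(\pi)$ finite values.

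**Proposition 7.** *Let $\chi$ be general, and let $Z'$ be any invariant pairing on $I(\chi^{-1})\times\pi$. Put $Z=Z'\circ\mathcal M_\chi$, $\mathcal L=\operatorname{res}Z$ and $\mathcal L'=\operatorname{res}Z'$.*

*(a) If $F=k_\infty$, then either $\mathcal L=\mathcal L'=0$, or $\operatorname{ord}(\mathcal L-\gamma^\circ\mathcal L')>\operatorname{ord}\mathcal L$.*

*(b) If $F$ is $p$-adic, $\pi$ is unramified and $\pi_N$ is semisimple, then $\mathcal L=\gamma^\circ\mathcal L'$.*

*Proof.* Consider six pairings: $\mathcal L$, $\mathcal T$, $Z|_{\mathcal S(\bar N_H)}$, and their primed versions. If $F=k_\infty$, let $r$ be the least index at which one of them has a nonzero term, and write $*$ for $r$. If there is no such $r$, Lemma 6 gives $\mathcal L=\mathcal L'=0$.

The six starred pairings factor through $\pi_N$. Also $Z_*$ and $Z'_*$ are $M$-invariant, and on $\mathcal S(\bar N_H)$ they depend only on $f^\flat$. For $F=k_\infty$ this follows from (8), since $\mathcal S(\bar N_H)$ is $\mathfrak g$-stable. For $p$-adic $F$, the pairings $Z_*$ and $Z_*'$ are $\bar N$-invariant in $f$ on the whole induced space, because $a_t^{-1}\bar na_t\to1$.

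Suppose that all six vanish on $W_{i-1}$. We restrict them to $W_i/W_{i-1}=\tau\otimes|\det|^{3/2}$.

*Step 1: the Tate integral.* Taking leading terms in (2) gives
$$\mathcal T_*(\hat h,\xi)=\mathcal L_*(\xi)\int h(t)\,\nu\chi(t)|t|^{1/2}d^\times t\qquad(h\in C_c^\infty(F^\times)).$$
By the $A$-equivariance of $\mathcal T$, Lemma 4 with $n=1$ applies to $h\mapsto\mathcal T_*(\hat h,\xi)$. So $\mathcal T_*=0$ if and only if $\mathcal L_*=0$. Moreover
$$\mathcal T_*(\phi,\xi)=\gamma(\nu\chi)^{-1}\mathcal L_*(\xi)\int\phi(x)\,(\nu\chi)(x)^{-1}|x|^{1/2}d^\times x\qquad(\phi\in C_c^\infty(F^\times)).$$

Now $\mathcal T(n_{-1}a_t\xi)=\chi(t)^{-1}|t|^{5/2}\mathcal T(n_{-1/t}\xi)$. So for $b\in C_c^\infty(F^\times)$, the functional $\int b(t)\mathcal T(n_{-1}a_t\xi)\,d^\times t$ has the form $\mathcal T(\phi,\xi)$. Its starred term is
$$\gamma(\nu\chi)^{-1}\int b(t)\,\mathcal L_*(a_t\xi)\,d^\times t. \tag{9}$$

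*Step 2: the open $\bar P$-orbit.* Let $f$ have compact support in $\{\det y\ne0\}$. Since $n_{-1}^{-1}e=e+e_\theta$, formula (1) becomes
$$Z(f,a_u\xi)=c\int_{M\times\bar N}f\big(\bar n^{-1}m^{-1}(e+e_\theta)\big)\,\mathcal T(n_{-1}a_um\,\bar n_u\xi)\,|\det m|^{-3}\,d^\times m\,d\bar n .$$
Here $\bar n_u=a_u^{-1}\bar na_u$, and $c>0$ depends only on Haar measures. The integral of the first factor over $\bar N$ is $\chi(\det m)|\det m|^{5/2}f^\flat(m)$.

By density, we may assume that the test function on $M\times\bar N$ is a convolution in the variable $m$ with some $b\in C_c^\infty(A)$. Then (9) applies. We may also replace $\bar n_u\xi$ by $\xi$. In the $p$-adic case they are equal for small $u$. In the archimedean case they differ by $O(u)$, and $\mathcal T$ has no terms below $r$. We obtain
$$Z_*(f,\xi)=\frac{c}{\gamma(\nu\chi)}\int f^\flat(y)\,\chi(\det y)|\det y|\,\mathcal L_*(\tau(y)\xi)\,d^\times y.$$

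*Step 3: the Godement–Jacquet integral.* By (4) and $M$-invariance, Lemma 4 with $n=2$ applies to $Z_*$. Thus $Z_*|_{\mathcal S(\bar N_H)}=0$ if and only if $\mathcal L_*=0$. When $\widehat{f^\flat}\in C_c^\infty(\mathrm{GL}_2)$, we have $Z_*(f,\xi)=\int\alpha(m)J_m(f)\,d^\times m$, where
$$\alpha(m)=c\,g_\tau(\chi)^{-1}\chi(\det m)^{-1}|\det m|\,\mathcal L_*(\tau(m)^{-1}\xi).$$
Steps 1–3 apply equally to $Z'$, with $\chi^{-1}$ in place of $\chi$. They give a function $\alpha'$.

*Step 4: comparison.* Fix $\xi\in\pi$ with image in $W_i$. For $F=k_\infty$, the functional $T=Z'_*(\cdot,\xi)\circ q^j$ is $\bar N$-invariant on $I(\chi^{-1})$ for large $j$, by (8) and Lemma 3(b). For $p$-adic $F$ take $j=0$. The functional
$$T_\beta-\int\beta(m)\,\mathsf q(m)^j\,\alpha'(m)\,J_m\,d^\times m$$
is $\bar N$-invariant and vanishes on $\mathcal S(\bar N_H)$. It is unchanged by $(\cdot)_{\beta'}$ if $\beta'=1$ on the support of $\beta$. By Lemma 3(a) it is zero.

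Compose this identity with $\mathcal M_\chi$, which commutes with $\bar N_H$, and restrict to $\mathcal S(\bar N_H)\subset I(\chi)$. Since $Z_*=Z'_*\circ\mathcal M_\chi$, equation (5) gives $\alpha(m)=\chi(\det m)^{-2}\alpha'(m)$. Setting $m=1$ and using Lemma 5, we get
$$\mathcal L_*=\gamma^\circ\mathcal L'_*\quad\text{on }W_i.$$
In particular, the six starred pairings are either all zero or all nonzero on $W_i$.

For (a), take the first $i$ at which they are nonzero. Then $\operatorname{ord}\mathcal L=(r,i)$, and $\mathcal L-\gamma^\circ\mathcal L'$ has larger order. For (b), any irreducible summand of $\pi_N$ can serve as $W_1$. Hence $(\mathcal L-\gamma^\circ\mathcal L')_*=0$, and Lemma 6 applies. ∎

## 5. The $p$-adic gamma operator

Let $F$ be $p$-adic, and let $\Omega$ be a Bernstein component with centre $\mathfrak Z_\Omega$. For $z\in\mathfrak Z_\Omega$ let $z^\vee$ be its transpose, so that $Z(z^\vee f,\xi)=Z(f,z\xi)$.

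**Lemma 8.** *There is $z_\chi\in\mathfrak Z_\Omega$ with $z_\chi^\vee I(\chi)\subset\iota_\chi\mathcal D$, such that each irreducible $\pi\in\Omega$ has $z_\chi(\pi)\ne0$ for general $\chi$.*

*Proof.* Filter $I(\chi)/\iota_\chi\mathcal D$ using (A).

- The closed orbit gives a representation induced from a character of $P$.
- On the open orbit, take the Fourier transform along $N/N^0$. The nonzero frequencies give $\iota_\chi\mathcal D$. The quotient is induced from a character of $AN$ trivial on $N$.
- On each remaining orbit, take the Fourier transform along $U_Q/[U_Q,U_Q]$. The zero frequency gives a subrepresentation of a principal series. The nonzero frequencies form one $M_Q$-orbit. They give a representation induced from a character of $AU$ trivial on $N$.

Each piece therefore embeds in some $\mathrm{Ind}_P^G(\varrho)$, where $N$ acts trivially on $\varrho$ and $a_\varpi$ acts by a scalar $c_i$. This scalar is a fixed nonzero multiple of $\chi(\varpi)$ or $\chi(\varpi)^2$.

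The components of the Bernstein centre of $M$ lying over a given component of $G$ are finite over it. So on the dual component of $\Omega$, the element $a_\varpi$ satisfies a monic polynomial $\mathsf P$ with coefficients in the centre of $G$. Take $z_\chi^\vee=\prod_i\mathsf P(c_i)$. ∎

By Lemma 8 and (3), for general $\chi$ the map $\operatorname{res}$ is a bijection from invariant pairings to $(N,\psi_\omega)$-functionals. With $z=z_{\chi^{-1}}$, put
$$\Gamma=\iota_{\chi^{-1}}^{-1}\,z^\vee\,\mathcal M_\chi\,\iota_\chi\in\mathrm{End}_G(\mathcal D).$$
This operator acts on $\Pi_{N,\psi_\omega}=(\mathcal D\otimes\Pi)_G$, functorially in the smooth representation $\Pi$. For irreducible $\pi\in\Omega$ define
$$R=\Gamma/\big(z(\pi)\gamma^\circ(\pi,\chi)\big)\in\mathrm{End}(\pi_{N,\psi_\omega}).$$
Then
$$\operatorname{res}(Z'\circ\mathcal M_\chi)=\gamma^\circ\cdot(\operatorname{res}Z')\circ R. \tag{10}$$

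Call $\pi$ *good* if there is $n\ge1$ such that $(R-1)^n=0$ for all nondegenerate $\omega$ and general $\chi$. Let $n(\pi)$ be the least such $n$.

**Lemma 9.** *If a Zariski dense set of $\pi\in\Omega$ are good with $n(\pi)\le n$, then the same holds for all irreducible $\pi\in\Omega$.*

*Proof.* A given $\pi$ is a quotient of a fibre of a universal induced representation $\Pi=\mathrm{Ind}_{P'}^G(\sigma\otimes\mathbb C[\mathcal X])$. Here $\sigma$ is supercuspidal, and $\mathcal X$ is the torus of unramified characters of the Levi subgroup of $P'$.

Filter $\Pi$ by the $P$-orbits on $P'\backslash G$. On the double coset $P'wP=P'wM(\mathcal O)N$, the twist by $x\in\mathcal X$ is trivialized $N$-equivariantly by the function $p'wmn\mapsto x(p')$. So each graded piece has the form $\mathcal V\otimes\mathbb C[\mathcal X]$, with $N$ acting only on $\mathcal V$. By exactness of coinvariants, $\Pi_{N,\psi_\omega}$ is free over $\mathbb C[\mathcal X]$.

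The factor $\gamma^\circ$ depends only on the cuspidal support, and is a rational function $g_1/g_2$ on $\mathcal X$. This is clear in the unramified case, and is proved in [GS2] in general. Choose a countable dense subset of the given points at which the fibre of $\Pi$ is irreducible. For general $\chi$, the operator $(g_2\Gamma-g_1z)^n$ vanishes on the coinvariants of all these fibres. By freeness it is zero. For general $\chi$ we may take $g_1g_2z$ nonzero at the point giving $\pi$, and the lemma follows. ∎

A Zariski dense set of unramified principal series are irreducible with semisimple Jacquet module. So Proposition 7(b) and Lemma 9 give
$$R=1\quad\text{for every unramified }\pi. \tag{11}$$
Here $E$, $\psi$ and $\chi$ may be arbitrarily ramified.

## 6. The global argument

Let $\pi$ be cuspidal, $\omega\in\mathfrak g_1(k)$ nondegenerate, and $S$ large, with set of finite places $S_f$. Put
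$$\mathcal W=\bigotimes_{v\in S_f}(\pi_v)_{N,\psi_\omega},\qquad R_S=\bigotimes_{v\in S_f}R_v .$$
We view $\mathcal L_\omega$ as a functional on $\pi_\infty\otimes\mathcal W$.

**Proposition 10.** *For general $\chi$, we have $\mathcal L_\omega\circ\big(1-\rho(\pi,\chi)R_S\big)^{n(\pi_\infty)}=0$.*

*Proof.* We may assume that $\mathcal L_\omega\ne0$ on $\pi_\infty\otimes\mathcal W$.

*Step 1: for $v\notin S$, we have $J_1(f_v^0)=L(\chi_v)/d(\chi_v)$.*

Fix data $\iota_\chi\Phi$ and $\xi$ at $S$ with $\int\Phi(g)\mathcal L_\omega(g\xi)\,dg\neq0$. Apply (C) both to $S$ and to $S\cup\{v\}$. This gives a meromorphic family of pairings $Z_\chi$ at $v$, with $\operatorname{res}Z_\chi$ independent of $\chi$, such that
$$Z_\chi(f_v^0,\xi_v^0)=c'\,L(\pi_v\times\chi_v)/d(\chi_v)$$
for a constant $c'\ne0$. By (10), (11) and injectivity of $\operatorname{res}$, we have $Z_{\chi^{-1}}\circ\mathcal M_{\chi_v}=\gamma^\circ Z_\chi$.

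Write $J(\chi_v)=J_1(f_v^0)$. The operator $\mathcal M_{\chi_v}$ acts on spherical vectors by $J(\chi_v)/J(\chi_v^{-1})$. It follows that
$$J^*(\chi_v)=J(\chi_v)\,d(\chi_v)/L(\chi_v)$$
is invariant under $\chi_v\mapsto\chi_v^{-1}$. As a function of $\chi_v(\varpi)$, it is holomorphic on the closed unit disc. Its value at $0$ is $1$, by dominated convergence. By Liouville's theorem $J^*=1$.

*Step 2: the Eisenstein series.* For $f\in I(\chi_S)$ put $\mathcal E^*(f)=d^S(\chi)L^S(\chi)^{-1}\mathcal E(f)$. By Step 1, its Fourier coefficient along $\bar N_H$ is $J_1(f)$, taken over $k_S$. Langlands' functional equation says that $\mathcal E^*(f)$ is a scalar multiple of $\mathcal E^*(\mathcal M_{\chi_S}f)$. Comparing these Fourier coefficients shows that the scalar is $1$.

*Step 3: conclusion.* Put $\lambda(\chi)=L^S(\pi\times\chi)/L^S(\chi)$. If $x\in\mathcal W$ is represented by $\Phi_f\otimes\xi_f$, define an archimedean pairing by
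$$Z^x_\chi(f,\xi)=\int_{G(k)\backslash G(\mathbb A)}\mathcal E^*(f\otimes\iota_\chi\Phi_f)\cdot(\xi\otimes\xi_f).$$
By (C) and continuation, $\operatorname{res}Z_\chi^x=\lambda(\chi)\mathcal L^x$, where $\mathcal L^x=\mathcal L_\omega(\cdot\otimes x)$. Step 2 and (10) give
$$Z_\chi^x=\Big(\prod_{v\in S_f}\gamma_v^\circ\Big)\,Z_{\chi^{-1}}^{R_Sx}\circ\mathcal M_{\chi_\infty}.$$
Tate's functional equation and $\prod_{v\in S}\chi_v(-1)=1$ give
$$\prod_{v\in S}\gamma_v^\circ\cdot\lambda(\chi^{-1})/\lambda(\chi)=\rho .$$
By Proposition 7(a), the functional $\mathcal L^{(1-\rho R_S)x}$ is therefore zero or has larger order than $\mathcal L^x$. There are at most $n(\pi_\infty)$ finite orders, so iterating proves the proposition. ∎

**Corollary 11.** *If every finite component of $\pi$ is good, then Theorem 1 holds for $\pi$.*

*Proof.* By (B), choose $\omega$ and $S$ with $\mathcal L_\omega\ne0$. The operator $R_S$ is unipotent. If $\rho\ne1$, then $1-\rho R_S$ is invertible, which contradicts Proposition 10. ∎

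Together with (11), this proves Theorem 1 for $\pi$ unramified at all finite places. It also proves Corollary 2.

## 7. Arbitrary ramification

It remains to prove that every irreducible representation of $p$-adic $G_2$ is good.

### 7.1. From global to local

The next lemma says that the Fourier coefficients of a single cuspidal representation detect all of its local twisted coinvariants.

**Lemma 12.** *Let $\pi$ be cuspidal and $v$ a finite place. Let $C\subset N$ be the centre of $U_Q$, and let $\omega_0\in\mathfrak g_1(k)$ be such that $\eta=\psi_{\omega_0}|_C$ is nontrivial. Suppose that $\xi\in\pi_v$ satisfies $\mathcal L_\omega(\xi\otimes\pi^v)=0$ for all rational $\omega$ that are $v$-adically near $\omega_0$. Then $\xi$ has zero image in $(\pi_v)_{N,\psi_{\omega_0}}$.*

*Proof.* Let $\mathcal K_\eta$ be the set of $\xi'\in\pi_v$ such that the global $(C,\eta)$-coefficient vanishes on $\xi'\otimes\pi^v$. We first show that each $\xi'\in\mathcal K_\eta$ has zero image in $(\pi_v)_{C,\eta}$.

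The group $C$ is two-dimensional, and $\mathrm{SL}_2\subset M_Q$ acts on it by the standard representation. So every rational $\eta'$ near $\eta$ equals $m\eta$ for some $m\in M_Q(k)$ near $1$ at $v$. Such an $m$ fixes $\xi'$, and hence $\xi'\in\mathcal K_{\eta'}$.

Let $\xi''$ be the $\eta$-isotypic projection of $\xi'$ under a large compact subgroup of $C(k_v)$. Then all $C$-Fourier coefficients vanish on $\xi''\otimes\pi^v$. So all forms in $\xi''\otimes\pi^v$ vanish at $1$. The vectors with this last property form a proper $G(k)$-stable subspace of $\pi_v$, which is zero by weak approximation. Thus $\xi''=0$, as required.

Now let $\xi'$ be the $\psi_{\omega_0}$-isotypic projection of $\xi$ under a large compact subgroup of $N(k_v)$. Then $\mathcal L_\omega(\xi'\otimes\pi^v)=0$ for every rational $\omega$. The group $C$ contains $[N,N]$, on which $\eta$ is trivial. So the $(C,\eta)$-coefficient is a sum of coefficients $\mathcal L_\omega$, and $\xi'\in\mathcal K_\eta$. Hence $\xi'$, and therefore $\xi$, has zero image in $(\pi_v)_{N,\psi_{\omega_0}}$. ∎

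**Proposition 13.** *Suppose that Theorem 1 holds for $\pi$ and all $\chi$, and that $\pi_w$ is good for all finite $w\ne v$. Then $\pi_v$ is good, and*
$$n(\pi_v)\le n:=n(\pi_\infty)+\sum_{w\ne v\text{ finite}}\big(n(\pi_w)-1\big).$$

*Proof.* The sum is finite by (11). Every character of $k_v^\times$ is a component of a Hecke character $\chi$. There are countably many pairs $(\omega,S)$, so a general $\chi$ is general for all of them.

The operators $R_w$ commute, and $R_v-1$ lies in the ideal generated by $R_S-1$ and the $R_w-1$ for $w\ne v$. Since $\rho=1$, Proposition 10 gives $\mathcal L_\omega\circ(R_v-1)^n=0$ for all rational nondegenerate $\omega$.

The nondegenerate $M(k_v)$-orbits are open, so each contains a point $\omega_0$ as in Lemma 12. Let $\xi\in\pi_v$ represent an element of the image of $(R_v-1)^n$ for $\omega_0$. Every nearby $\omega$ is obtained from $\omega_0$ by an element of $M(k_v)$ fixing $\xi$. So $\xi$ also represents an element of that image for $\omega$, and $\mathcal L_\omega(\xi\otimes\pi^v)=0$. Lemma 12 now shows that $(R_v-1)^n=0$. ∎

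### 7.2. Input from the theta correspondence

We use the following results of Gan–Savin [GS2, §2, the main theorem and its proof]. The field $k$ is totally real.

**(D)** Theorem 1 holds for $\pi$ if $\pi_\infty$ is spherical and $\pi$ has either a nonzero cuspidal theta lift to $\mathrm{PGSp}_6$, or a nonzero theta lift to an inner form of $\mathrm{PGL}_3$.

**(E)** Call an irreducible representation of $p$-adic $G_2$ *of the first kind* if its theta lift to $\mathrm{PGSp}_6$ is nonzero. A supercuspidal representation of the first kind has a nonzero functional invariant under the pointwise stabilizer of some quaternion subalgebra of the octonions.

**(F)** Any other supercuspidal representation of $G(k_v)$ is the $v$-component of a cuspidal $\pi$ as in (D), each of whose other finite components is non-supercuspidal or of the first kind.

### 7.3. Globalization

Given a $p$-adic field $F$, choose a totally real $k$ with $k_v=F$. Choose another finite place $v_1$ and a generic supercuspidal $\sigma_1$ of $G(k_{v_1})$ whose theta lift to $\mathrm{PGSp}_6$ is supercuspidal. Depth-zero representations attached to characters in general position of the Coxeter torus are examples [KLS, GS1]. If $\pi_{v_1}=\sigma_1$, the global theta lift of $\pi$ is cuspidal.

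For a subgroup $G'\subset G$, an automorphic character $\vartheta$ of $G'$, and $\Phi=\otimes\Phi_w\in C_c^\infty(G'(\mathbb A),\vartheta\backslash G(\mathbb A))$, put
$$P_\Phi(g)=\sum_{\delta\in G'(k)\backslash G(k)}\Phi(\delta g).$$
We always take $\Phi_{v_1}$ to generate $\sigma_1$, so that $P_\Phi$ is cuspidal. Unless stated otherwise, all other $\Phi_w$ are spherical, including the archimedean ones. By unfolding, any cuspidal $\pi$ not orthogonal to $P_\Phi$ has a nonzero $(G',\vartheta)$-period.

**Step 1: $\sigma_1$ is good.** Take $G'=U$ and $\vartheta$ generic. Choose $\Phi_\infty$ supported far out in the positive chamber. By reduction theory, if $g$ and $\delta g$ both lie in the support of $\Phi$, then $\delta$ lies in the Borel subgroup. The maximal torus acts freely on generic characters. So the Whittaker coefficient of $P_\Phi$ equals $\Phi$ on that support, and $P_\Phi\ne0$.

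We obtain a globally generic $\pi$ with $\pi_{v_1}=\sigma_1$, spherical elsewhere. Its theta lift is nonzero [GRS]. By (D) and Proposition 13, $\sigma_1$ is good.

**Step 2: non-supercuspidal representations.** Let $\Omega$ be a non-cuspidal component at $v$, and let $0\ne z\in\mathfrak Z_\Omega$. Every cuspidal support in $\Omega$ carries a generic representation. So we can choose a nonzero $\Phi_v\in z\,C_c^\infty(U,\vartheta\backslash G)$.

The construction of Step 1 now gives a globally generic $\pi$ with $\pi_v\in\Omega$, $z(\pi_v)\ne0$ and $\pi_{v_1}=\sigma_1$, spherical elsewhere. As $z$ varies, these $\pi_v$ are Zariski dense in $\Omega$. By (D) and Proposition 13 they are good, with $n(\pi_v)\le n(\pi_\infty)+n(\sigma_1)$.

The lengths $n(\pi_\infty)$ are uniformly bounded for spherical $\pi_\infty$. Indeed, by the Iwasawa decomposition, the spherical vector generates the Harish-Chandra module of $(\pi_\infty)_N$ over $U(\mathfrak m)$. The centre of $U(\mathfrak m)$ is finite over that of $U(\mathfrak g)$. So this module has a filtration of bounded length whose quotients are each generated by a spherical vector with an infinitesimal character. For products of $\mathrm{GL}_2(\mathbb R)$, such modules have bounded length.

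By Lemma 9, every irreducible representation in $\Omega$ is good.

**Step 3: supercuspidal $\sigma$ of the first kind.** Apply (E) to $\sigma$ and $\sigma_1$. Choose a quaternion algebra over $k$ with the resulting localizations at $v$ and $v_1$, and embed it in the split octonions. Let $V_7$ be the space of trace-zero octonions. Let $x_0=(\mathbf i,\mathbf j)\in V_7^2$ be a pair of standard generators of the quaternion algebra. Take $G'$ to be the stabilizer of $x_0$, and $\vartheta=1$.

Supercuspidal representations of $G$ are projective and unitary. So (E) implies that $\sigma$ and $\sigma_1$ embed in the local spaces $C_c^\infty(G'\backslash G)$. Choose $\Phi$ with $\Phi_v\in\sigma$, $\Phi_{v_1}\in\sigma_1$ and $\Phi(1)\ne0$.

Only finitely many cosets $\delta\ne1$ have $\Phi(\delta)\ne0$. Choose a nonzero isotropic $y\in V_7(k)$ such that $\langle y,\delta^{-1}x_0\rangle\ne\langle y,x_0\rangle$ in $k^2$ for all of them. Choose a place $w$ of good reduction where $y$ remains nonzero and these inequalities persist modulo $w$. Multiply $\Phi_w$ by the indicator function of
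$$\langle y,g^{-1}x_0\rangle\equiv\langle y,x_0\rangle\pmod w .$$
Then $P_\Phi(1)=\Phi(1)\ne0$. The new $\Phi_w$ is invariant under the stabilizer of $y$ modulo $w$, which contains a pro-$p$ Iwahori subgroup.

We obtain a cuspidal $\pi$ with a nonzero $G'$-period $\mathcal P$. It has $\pi_v=\sigma$ and $\pi_{v_1}=\sigma_1$, it is non-supercuspidal at $w$, and it is spherical elsewhere.

Its theta lift is nonzero, by the following computation of Gross–Savin [GrS]. Consider the abelian unipotent radical of split $E_7$ formed by the Hermitian $3\times3$ octonion matrices. Along it, the nonconstant Fourier coefficients of the minimal representation occur exactly at the matrices of rank one. The rank one matrices with symmetric part $\mathrm{diag}(1,\mathrm N\mathbf i,\mathrm N\mathbf j)$ correspond to pairs of anticommuting trace-zero octonions of norms $\mathrm N\mathbf i$ and $\mathrm N\mathbf j$. These pairs form the single orbit $G(k)x_0$. So the corresponding Fourier coefficient of the lift of $\xi\in\pi$ is
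$$\int_{G'(\mathbb A)\backslash G(\mathbb A)}\Theta_{x_0}(g)\,\overline{\mathcal P(g\xi)}\,dg,$$
where $\Theta_{x_0}$ is the coefficient at $x_0$ of a form $\Theta$ in the minimal representation. Convolving $\Theta$ along the radical multiplies the integrand by an arbitrary Schwartz–Bruhat function of $g^{-1}x_0$. Hence the integral is nonzero for some choice of data.

By (D), Steps 1–2 and Proposition 13, $\sigma$ is good.

**Step 4: the remaining supercuspidal representations.** Take the globalization in (F). Its other finite components are good by Steps 2 and 3. So (D) and Proposition 13 apply.

Thus every irreducible representation of $p$-adic $G_2$ is good, and Corollary 11 proves Theorem 1. ∎
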